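\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\bl}{\operatorname{bl}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\sym}{\mathfrak{S}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\tS}{\widetilde{\mathfrak{S}}}
\newcommand{\tA}{\widetilde{\mathfrak{A}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

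\title{The Character Triple Conjecture for the alternating group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dade's conjecture counts the characters of given defect in a block by
local data. Sp\"ath reduced it to the Character Triple Conjecture for the
covering groups of the finite simple groups. We prove this conjecture for
the alternating group $\A_n$ and its double cover, for all $n\geq 8$ and
all primes. Following Brunat and Gramain, we compare blocks of the
symmetric group with wreath products in a way that respects the sign
character. We also obtain Dade's projective conjecture for the double
covers of the symmetric groups.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Fix a prime $p$, with valuation $\nu$, and a finite group $G$. The
\emph{defect} of $\chi\in\Irr(G)$ is $d(\chi)=\nu(|G|/\chi(1))$, and
$\bl(\chi)$ denotes its $p$-block. By a \emph{chain} we mean a sequence
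$\sigma=(D_0<\dots<D_l)$ of $p$-subgroups, all normal in $D_l$. We write
$|\sigma|=l$, and $G_\sigma$ for the stabilizer of $\sigma$. Let $Z$ be a
central $p$-subgroup of $G$, and $B$ a block whose defect groups strictly
contain $Z$. Let $\mathcal C^d(B,Z)_\pm$ be the set of pairs
$(\sigma,\theta)$ such that
$$D_0=Z,\quad (-1)^{|\sigma|}=\pm1,\quad \theta\in\Irr(G_\sigma),\quad
d(\theta)=d,\quad \bl(\theta)^G=B.$$
Dade's conjecture \cite{Dade} predicts that $G$ has equally many orbits on
these two sets. In its projective form, one also prescribes the central
character below $\theta$.

The \emph{Character Triple Conjecture} of Sp\"ath
\cite[Conjecture 6.3]{Sp17} asks for more. Whenever
$G\trianglelefteq\Gamma$, there should be an $N_\Gamma(Z)_B$-equivariant
bijection $\mathcal C^d(B,Z)_+/G\to\mathcal C^d(B,Z)_-/G$ such that
corresponding pairs satisfy
\begin{equation}\label{triples}
(\Gamma_{\sigma,\theta},G_\sigma,\theta)\sim_G
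(\Gamma_{\sigma',\theta'},G_{\sigma'},\theta').
\end{equation}
The relation $\sim_G$ is recalled in \S\ref{descent}. Our restriction to
normal chains is allowed by \cite[Proposition 6.10]{Sp17}. If this
conjecture holds for all quasi-simple groups, then Dade's projective
conjecture holds for all finite groups \cite{Sp17}, and so does the
Character Triple Conjecture itself, by a theorem of Rossi \cite{Ro}.

The conjecture has been verified for the sporadic groups, apart from the
two largest at $p=2$ (cf \cite[Theorem 9.2]{Sp17}), and for characters of
maximal defect when $p=2$ (cf \cite{RoMax}). For the symmetric group
$\sym_n$, the ordinary form of Dade's conjecture is due to Olsson and Uno
\cite{OU1} for $p$ odd, and to An \cite{An} for $p=2$. For the alternating
group $\A_n$, the inductive Alperin--McKay and Alperin weight conditions
are known (cf \cite{Sp13}, \cite{Den} and \cite{Ma}), and blocks with
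abelian defect groups are perfectly isometric to their Brauer
correspondents (cf \cite{FH}, and \cite{Li} for the double covers). These
results do not count the characters of a given positive height. As far as
we know, even the numerical form of Dade's conjecture was open in general
for $\A_n$ and its double cover $\tA_n$. Our main result is the following.

\begin{theorem}\label{main}
Let $n=5$ or $n\geq8$. The Character Triple Conjecture holds for every
covering group of $\A_n$, for all primes, all blocks and all defects.
\end{theorem}

The proof also applies to $\A_7$ and $\tA_7$, and to $\A_6$ and $\tA_6$
when $\Gamma$ acts through $\sym_6$. We do not treat the exceptional covers
of $\A_6$ and $\A_7$, nor the exceptional automorphisms of $\A_6$.

We deduce Theorem~\ref{main} from a statement about the symmetric group.
Let $\tS_n$ be one of the two standard double covers of $\sym_n$, with
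central involution $z$ and sign character $\eps$. For $n\leq1$ we put
$\tS_n=\langle z\rangle$. The preimage of $H\leq\sym_n$ is written
$\widetilde H$, and $\chi\in\Irr(\widetilde H)$ is a \emph{spin character}
if $\chi(z)=-\chi(1)$.

\begin{theorem}\label{count}
Let $b$ be a $p$-block of $\tS_n$ of weight $w$, where $w\geq1$ if $p$ is
odd and $w\geq2$ if $p=2$. Fix an integer $d$ and a sign $\zeta$. For a
chain $\sigma$ of $\A_n$ starting at $1$, put
$$I(\sigma)=\{\chi\in\Irr((\tS_n)_\sigma)\mid d(\chi)=d,\
\chi(z)=\zeta\chi(1),\ \bl(\chi)^{\tS_n}=b\}.$$
Then, summing over the $\sym_n$-orbits of such chains, we have
\begin{enumerate}
\item $\sum_\sigma(-1)^{|\sigma|}\,|I(\sigma)|=0$,
\item $\sum_\sigma(-1)^{|\sigma|}\,
|\{\chi\in I(\sigma)\mid\eps\chi=\chi\}|=0$.
\end{enumerate}
\end{theorem}

The guiding idea comes from the construction of basic sets for $\A_n$ by
Brunat and Gramain \cite{BG}. They use $p$-quotients to replace a block of
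weight $w$ by the group
$$G_{p,w}=N\wr\sym_w,\qquad N=\Z_p\rtimes\Z_{p-1}\leq\sym_p.$$
The runners of the abacus are arranged so that $\eps$ acts as a reflection,
whose fixed runner belongs to the character of $N$ of degree $p-1$. A
solution found in $G_{p,w}$ then descends to $\A_n$ by Clifford theory.
What matters for basic sets is that this correspondence is an isometry.
What matters here is that it preserves defects. We proceed in three steps.
\begin{itemize}
\item We express the correspondence, and its spin analogue, as an identity
between generating series which record defects and the action of $\eps$.
\item We write the alternating sum over chains as an exponential, with one
term for each affine group $\F_p^c\rtimes\GL_c(p)$. The term $c=1$ yields
exactly the inverse of the series of the groups $G_{p,w}$.
\item We show that the terms with $c\geq2$ contribute nothing. There is one
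exception, for spin characters with $p=c=2$, and it is exactly the factor
by which the comparison with $G_{2,w}$ fails.
\end{itemize}

Section~\ref{part2} contains the descent to $\A_n$ and the facts we need
about blocks. The three steps occupy Sections~\ref{part3}, \ref{part4}
and~\ref{part5}. In Section~\ref{part6} we prove both theorems and derive
some consequences.

\section{Results on chains and blocks}\label{part2}

\subsection{Descent to the alternating group}\label{descent}
The relation $(H_1,M_1,\theta_1)\sim_G(H_2,M_2,\theta_2)$ between character
triples means the following (cf \cite[Definition 3.6]{Sp17}).
\begin{itemize}
\item[(a)] We have $GH_1=GH_2$ and $M_i=G\cap H_i$, and $H_i$ contains the
centralizer in $GH_i$ of a defect group of $\bl(\theta_i)$.
\item[(b)] There are projective representations of $H_1$ and $H_2$,
associated with $\theta_1$ and $\theta_2$, with the same factor set on
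$H_1/M_1\cong H_2/M_2$ and the same scalar values on $C_{GH_1}(G)$.
\item[(c)] For $G\leq J\leq GH_1$, the resulting bijection
$\Irr(J\cap H_1\mid\theta_1)\to\Irr(J\cap H_2\mid\theta_2)$ preserves the
induced block of $J$.
\end{itemize}
The centralizer condition is automatic in (\ref{triples}). Indeed, the last
term $Q$ of $\sigma$ is normal in $G_\sigma$, so it lies in every defect
group, and an element centralizing $Q$ fixes $\sigma$. Moreover, a block of
$G_\sigma$ induces to the block of $G$ with idempotent $e$ if and only if
it is a summand of $\Br_Q(e)$ (cf \cite[Theorem 4.14]{Na}).

In this subsection, $n\geq5$ and $(G,X)$ is $(\A_n,\sym_n)$ or
$(\tA_n,\tS_n)$. Thus $C_X(G)=Z(G)=Z(X)$. We consider chains of $G$
starting at $O_p(G)$. They correspond to the chains of $\A_n$ starting at
$1$, compatibly with stabilizers.

\begin{lemma}\label{clifford}
Restriction of characters gives a bijection between the $X$-orbits of pairs
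$(\sigma,\{\chi,\eps\chi\})$ with $\chi\in\Irr(X_\sigma)$ and the
$X$-orbits of pairs $(\sigma,\theta)$ with $\theta\in\Irr(G_\sigma)$. The
block $\bl(\chi)^X$ covers $\bl(\theta)^G$.

If $\eps\chi=\chi$, then the orbit of $(\sigma,\theta)$ is a union of two
$G$-orbits and $d(\theta)=d(\chi)$. Otherwise it is a single $G$-orbit,
$\chi$ extends $\theta$, and $d(\theta)=d(\chi)-\nu(2)$.
\end{lemma}

\begin{proof}
We have $\eps\chi=\chi$ if and only if $X_{\sigma,\theta}\leq G$, and then
$\chi$ is induced from $\theta$. This includes the case
$X_\sigma=G_\sigma$. Clifford theory now gives everything but the assertion
on blocks. For that, let $e$ be the sum of the idempotents of the
$X$-conjugates of $\bl(\theta)^G$. It is also the sum of the idempotents of
the blocks of $X$ covering $\bl(\theta)^G$. Since $\theta$ belongs to
$\Br_Q(e)$, so does $\chi$.
\end{proof}

\begin{proposition}\label{reduction}
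Let $B$ be a block of $G$ with non-central defect groups. Suppose that the
identities (1) and (2) of Theorem~\ref{count}, with $X$ in place of
$\tS_n$, hold for all $d$, all central characters and all blocks of $X$
covering $B$. Then the Character Triple Conjecture holds for $B$ and
$Z=O_p(G)$, for every $\Gamma$ that acts on $G$ by automorphisms induced
by~$X$.
\end{proposition}

\begin{proof}
Consider the $X$-orbits of pairs $(\sigma,\theta)$ such that
$\bl(\theta)^G$ is conjugate to $B$. By Lemma~\ref{clifford} and the
hypothesis, those of even length can be matched with those of odd length so
as to preserve $d(\theta)$, the character of $Z(G)$ below $\theta$, and the
group $GX_{\sigma,\theta}\in\{G,X\}$. This group is the stabilizer of the
$G$-orbit of $(\sigma,\theta)$, and each $X$-orbit contains exactly one
$X_B$-orbit of pairs belonging to $B$. We therefore obtain an
$X_B$-equivariant bijection
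$\mathcal C^d(B,Z)_+/G\to\mathcal C^d(B,Z)_-/G$.

Let $(\sigma,\theta)$ correspond to $(\sigma',\theta')$. For $\Gamma=G$,
relation (\ref{triples}) only requires equal central characters and equal
induced blocks, so it holds. The same applies to $\Gamma=X$ if
$X_{\sigma,\theta}\leq G$. Otherwise, choose extensions $\chi$ and $\chi'$
of $\theta$ and $\theta'$ to $X_\sigma$ and $X_{\sigma'}$. Multiplication
by $\eps$ commutes with block induction, and it permutes the blocks
covering $B$ transitively. Replacing $\chi'$ by $\eps\chi'$ if necessary,
we get $\bl(\chi)^X=\bl(\chi')^X$ and
$\bl(\eps\chi)^X=\bl(\eps\chi')^X$. Representations affording $\chi$ and
$\chi'$ then satisfy (b) and (c).

Finally, by the Butterfly Theorem \cite[Theorem 5.3]{Sp17}, relation
(\ref{triples}) depends only on the group of automorphisms of $G$ induced
by $\Gamma$. This is the group induced by $G$ or by $X$.
\end{proof}

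\subsection{Blocks of chain stabilizers}
We recall the labelling of characters and blocks (cf \cite{JK} and
\cite{Ol}). A partition $\lambda$ of $n$ labels a character of $\sym_n$ of
degree $n!/h_\lambda$, where $h_\lambda$ is the product of the hook
lengths. Multiplication by $\eps$ replaces $\lambda$ by its conjugate
$\lambda^*$. A strict partition $\lambda$ with $\ell(\lambda)$ parts labels
one $\eps$-stable spin character if $n-\ell(\lambda)$ is even, and a pair
$\chi\neq\eps\chi$ otherwise. The degree is
\begin{equation}\label{schur}
2^{\lfloor(n-\ell(\lambda))/2\rfloor}\,\frac{n!}{\bar h_\lambda},\qquad
\bar h_\lambda=\prod_i\lambda_i!\,
\prod_{i<j}\frac{\lambda_i+\lambda_j}{\lambda_i-\lambda_j},
\end{equation}
and $\bar h_\lambda$ is the product of the bar lengths of $\lambda$.

The \emph{core} of a character of $\sym_n$ is the $p$-core of its label.
For $p$ odd, the core of a spin character is the $p$-bar core of its label,
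and we regard bar cores as distinct from ordinary cores. For $p=2$, it is
the $2$-core of the partition
$$\operatorname{dbl}(\lambda)=(\lceil\lambda_1/2\rceil,
\lfloor\lambda_1/2\rfloor,\lceil\lambda_2/2\rceil,
\lfloor\lambda_2/2\rfloor,\dots).$$
The characters of $\tS_n$ with core $\gamma$ form a union of blocks, of
\emph{weight} $w=(n-|\gamma|)/p$, and they form a single block if $w>0$.
For spin characters with $p=2$, this is the theorem of Bessenrodt and
Olsson \cite{BO}.

The next lemma is known (cf \cite{Pu} and \cite{Ca}). We recall the
argument.

\begin{lemma}\label{blocks}
Let $\sigma$ be a chain of $\sym_n$ whose last term $Q$ has $k$ fixed
points, so that its stabilizer has the form $H=\sym_k\times H'$. If
$\chi\in\Irr(\widetilde H)$ lies over a character of $\tS_k$ with core
$\gamma$, then $\bl(\chi)^{\tS_n}$ has core $\gamma$.
\end{lemma}

\begin{proof}
Let $e_{n,\gamma}$ be the sum of the idempotents of the blocks with core
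$\gamma$. It is enough to prove that $\Br_Q(e_{n,\gamma})=e_{k,\gamma}$.
For $p$ odd, we regard $Q$ as a subgroup of $\tS_n$. For $p=2$ we may work
in $\sym_n$, because block idempotents are supported on elements of odd
order, and such an element centralizes $\widetilde Q$ if and only if its
image centralizes $Q$.

If $Q$ is generated by a $p$-cycle, the claim follows from Brauer's second
main theorem together with the Murnaghan--Nakayama rule or its spin
analogue, since removing a $p$-hook or a $p$-bar preserves the core. By
iteration, it holds for groups generated by disjoint $p$-cycles. If $u$ has
order $p$, then the group $D$ generated by its cycles is normal in the
centralizer of $u$. Hence the central idempotent
$\Br_{\langle u\rangle}(e_{n,\gamma})$ is supported on the centralizer of
$D$, and so equals $\Br_D(e_{n,\gamma})$. For general $Q\neq1$, take
$u\in Z(Q)$ of order $p$, and apply induction to the action of $Q$ on the
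fixed points of $u$.
\end{proof}

\section{Blocks and wreath products}\label{part3}

\subsection{Counting series}
Let $\mathcal R=\Z[t^{\pm1},y]/(y^2-t^{-\nu(2)})$. The monomials $t^d$ and
$t^dy$ form a $\Z$-basis of $\mathcal R$. For $H\leq\sym_n$ and
$\chi\in\Irr(\widetilde H)$, put $\delta(\chi)=\nu(|H|/\chi(1))$. We define
$$K_1(H)=\sum_{\chi\in\Irr(H)}t^{\delta(\chi)},\qquad
K_2(H)=\sum_{\chi\in\Irr(H),\ \eps\chi=\chi}t^{\delta(\chi)},$$
$$K_3(H)=\sum_{\chi\text{ spin},\ \eps\chi=\chi}t^{\delta(\chi)}
+\sum_{\{\chi,\eps\chi\}\text{ spin},\ \eps\chi\neq\chi}
t^{\delta(\chi)}y.$$

It is convenient to describe $K_3$ by superalgebras (cf
\cite[Chapters 12 and 13]{Kl}). The algebra $T(H)=\C\widetilde H/(z+1)$,
graded by $\eps$, is a direct sum of simple superalgebras $S$. A summand of
\emph{type M} is a matrix algebra, of size $a$ say, and corresponds to an
$\eps$-stable spin character of degree $a$. We put
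$\langle S\rangle=t^{-\nu(a)}$. A summand of \emph{type Q} has the form
$M_a(\C)\otimes\C[c]$, with $c$ odd and $c^2=1$, and corresponds to a pair
of spin characters of degree $a$. We put $\langle S\rangle=t^{-\nu(a)}y$.
Then
$$K_3(H)=t^{\nu(|H|)}\sum_S\langle S\rangle.$$
The graded tensor square of $\C[c]$ is a matrix algebra of size $2$, so
$\langle S\otimes S'\rangle=\langle S\rangle\langle S'\rangle$. Lifts of
permutations with disjoint supports commute, unless both are odd, in which
case their commutator is $z$. Hence $T(H\times H')=T(H)\otimes T(H')$.

Let $\BB$ be the direct product of the Burnside groups of all the $\sym_n$,
$n\geq0$, and write $[H]$ for the class of $\sym_n/H$. The rule
$[H][H']=[H\times H']$ makes $\BB$ a commutative ring. By the above,
$[H]\mapsto K_i(H)x^n$ defines ring homomorphisms
$$K_i\colon\BB\longrightarrow\mathcal R[[x]]\qquad(i=1,2,3).$$
For $H\leq\sym_e$ with $e\geq1$, put $\Exp[H]=\sum_{m\geq0}[H\wr\sym_m]$.
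We extend $\Exp$ to all elements without constant term by
$\Exp(u+v)=\Exp(u)\Exp(v)$ and continuity. Finally, we set
$$\mathbf e=\sum_{n\geq0}[\sym_n],\qquad
\Phi_i(x)=K_i(\mathbf e)\quad(i=1,2,3),\qquad
\Phi_0(x)=\sum_\lambda t^{2\nu(h_\lambda)}x^{2|\lambda|},$$
the last sum being over all partitions.

\subsection{Wreath products}

\begin{lemma}\label{wreath}
Let $H\leq\sym_e$.
\begin{enumerate}
\item $K_1(\Exp[H])$ is the product of the $\Phi_1(t^{\delta(\psi)}x^e)$
for $\psi\in\Irr(H)$.
\item $K_2(\Exp[H])$ has one factor for each orbit of $\eps$ on $\Irr(H)$.
A pair $\{\psi,\eps\psi\}$ gives $\Phi_0(t^{\delta(\psi)}x^e)$. A stable
$\psi$ gives $\Phi_2(t^{\delta(\psi)}x^e)$ if $e$ is odd, and
$\Phi_1(t^{\delta(\psi)}x^e)$ if $e$ is even.
\item $K_3(\Exp[H])$ has one factor
$\Phi_j(t^{\nu(|H|)}\langle S\rangle x^e)$ for each simple summand $S$ of
$T(H)$. Here $j=3$ if $S$ has type M and $e$ is odd, or $S$ has type Q and
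$e$ is even. Otherwise $j=1$.
\end{enumerate}
In particular, let $u\in\BB$ be homogeneous of positive degree. If
$K_1(u)=K_2(u)=0$, then $K_1(\Exp u)=K_2(\Exp u)=1$. If $K_3(u)=0$, then
$K_3(\Exp u)=1$.
\end{lemma}

\begin{proof}
The characters $\chi$ of $H\wr\sym_m$ are labelled by families
$(\lambda_\psi)_{\psi\in\Irr(H)}$ of partitions of total size $m$, and
$\delta(\chi)=\sum_\psi(|\lambda_\psi|\delta(\psi)+\nu(h_{\lambda_\psi}))$.
This gives (1). The sign of $(h_1,\dots,h_m;g)$ is
$\eps(g)^e\prod\eps(h_i)$. So the label of $\eps\chi$ has, in position
$\eps\psi$, the partition $\lambda_\psi^*$ if $e$ is odd and $\lambda_\psi$
if $e$ is even. This gives (2).

For (3), say that units $\tau_1,\dots,\tau_{m-1}$ of a superalgebra form a
\emph{system of parity} $\pi$ if they are homogeneous of parity $\pi$, the
elements $\tau_i^2$ and $(\tau_i\tau_{i+1})^3$ are scalars, and
$\tau_i\tau_j=(-1)^\pi\tau_j\tau_i$ for $|i-j|>1$. After rescaling, these
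are the defining relations of the purely even algebra $\C\sym_m$ if $\pi$
is even, and of $T(\sym_m)$ if $\pi$ is odd.

Lifts $\tau_i\in T(H\wr\sym_m)$ of the Coxeter generators of $\sym_m$ form
a system of parity~$e$. We identify the $i$-th and $(i+1)$-th factors of
$T(H^m)=T(H)^{\otimes m}$ by the graded conjugation
$a\mapsto(-1)^{e|a|}\tau_ia\tau_i^{-1}$. This map then exchanges these two
factors and fixes the others. The tensor products of the identity elements
of the summands $S$ are permuted by $\sym_m$. The orbit in which each $S$
occurs $m_S$ times cuts out a matrix superalgebra of size
$m!/\prod m_S!$ over $\bigotimes_S W(S,m_S)$, where $W(S,m)$ denotes the
crossed product generated by $S^{\otimes m}$ and the $\tau_i$.

There is a system $(\rho_i)$ inside $S^{\otimes m}$ which induces the same
graded conjugations as $(\tau_i)$. If $S=\operatorname{End}(U)$ has type M,
take the graded flips of $U^{\otimes m}$. This system is even. If $S$ has
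type Q, take the flips of $(\C^a)^{\otimes m}$ multiplied by
$(c_i-c_{i+1})/\sqrt2$, as in the usual decomposition of the Sergeev
algebra. This system is odd. The elements $\rho_i^{-1}\tau_i$ supercommute
with $S^{\otimes m}$, and therefore form a system whose parity is the sum
of the two parities. Comparing dimensions, we find that $W(S,m)$ is
$S^{\otimes m}\otimes T(\sym_m)$ if $j=3$, and
$S^{\otimes m}\otimes\C\sym_m$ if $j=1$. Since $\langle\,\cdot\,\rangle$ is
multiplicative, (3) follows.

The last assertion holds because the number of factors of each kind is a
linear function of $K_1(H)$ and $K_2(H)$ in (1) and (2), and of $K_3(H)$
in (3).
\end{proof}

We apply this to $\Exp[N]=\sum_w[G_{p,w}]$. For $p$ odd, $N$ has $p-1$
linear characters, on which $\eps$ acts freely, and one character of degree
$p-1$. The spin characters of $\widetilde N$ have the same description. The
series $\Theta_i=K_i(\Exp[N])$ are therefore
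\begin{gather*}
\Theta_1=\Phi_1(tx^p)^p,\qquad
\Theta_2=\Phi_2(tx^p)\,\Phi_0(tx^p)^{(p-1)/2},\\
\Theta_3=\Phi_3(tx^p)\,\Phi_1(tyx^p)^{(p-1)/2}.
\end{gather*}
For $p=2$ we have $N=\sym_2$, and we set
$$\Theta_1=\Phi_1(tx^2)^2,\qquad\Theta_2=\Phi_0(tx^2),\qquad
\Theta_3=\Phi_3(tyx^2)\,\Phi_1(tx^4).$$
Again $\Theta_i=K_i(\Exp[N])$ for $i=1,2$, but now
$\Theta_3=K_3(\Exp[N])\,\Phi_1(tx^4)$.

\subsection{Cores and quotients}
Let $\Phi_{i,\gamma}$ be the part of $\Phi_i$ contributed by the characters
with core $\gamma$.

\begin{proposition}\label{quotient}
If $\Phi_{i,\gamma}\neq0$, then
$\Phi_{i,\gamma}=y_\gamma\,x^{|\gamma|}\,\Theta_i$, where
$y_\gamma=y^{|\gamma|-\ell(\gamma)}$ if $i=3$ and $p$ is odd, and
$y_\gamma=1$ otherwise.
\end{proposition}

\begin{proof}
The partitions $\lambda$ with $p$-core $\gamma$ are parametrized by their
$p$-quotients $(\lambda^{(1)},\dots,\lambda^{(p)})$. The hook lengths of
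$\lambda$ divisible by $p$ are $p$ times those of the quotient (cf
\cite[\S2.7]{JK}). This is the case $i=1$. With the convention of
\cite[Lemma 3.1]{BG}, which is also available for $p=2$, the partition
$\lambda^*$ has core $\gamma^*$ and quotient
$(\lambda^{(p)*},\dots,\lambda^{(1)*})$. Taking fixed points gives the case
$i=2$.

Let $i=3$. By (\ref{schur}), a strict partition $\lambda$ contributes
$t^{\nu(\bar h_\lambda)}y^{|\lambda|-\ell(\lambda)}x^{|\lambda|}$ to
$\Phi_3$. Suppose that $p$ is odd. The strict partitions with bar core
$\gamma$ and weight $w$ are parametrized by their bar quotients. These
consist of a strict partition $\lambda^{(0)}$ and $(p-1)/2$ ordinary
partitions, of total size $w$. The bar lengths of $\lambda$ divisible by
$p$ are $p$ times the bar lengths of $\lambda^{(0)}$ and the hook lengths
of the other components, and
$\ell(\lambda)\equiv\ell(\gamma)+\ell(\lambda^{(0)})\pmod2$ (cf
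\cite[\S4]{Ol}). As $y^2=1$, the formula follows.

Suppose that $p=2$. Write the even parts of $\lambda$ as $2\beta$, with
$\beta$ strict, and the odd parts as $2a_1+1>2a_2+1>\cdots$. Pairs of parts
of different parity do not affect $\nu(\bar h_\lambda)$. We have
$\nu((2a)!)=\nu((2a+1)!)=a+\nu(a!)$ and $y^2=t^{-1}$. Hence the
contribution of $\lambda$ is that of $\beta$ multiplied by
$(tyx)^{|\beta|}\,t^rx^{\sum(2a_i+1)}$, where
$$r=\sum_i\nu(a_i!)+\sum_{i<j}\nu\Bigl(\frac{a_i+a_j+1}{a_i-a_j}\Bigr).$$
Let $\xi$ be the self-conjugate partition with diagonal hook lengths
$2a_i+1$. The degree formula in Frobenius coordinates reads
$$h_\xi=\prod_i(a_i!)^2\,\prod_{i,j}(a_i+a_j+1)\Big/
\prod_{i<j}(a_i-a_j)^2,$$
so $\nu(h_\xi)=2r$. A $2$-core is determined by the number of nodes of even
content minus the number of nodes of odd content. This difference is
$\sum(-1)^{a_i}$ for both $\xi$ and $\operatorname{dbl}(\lambda)$. So the
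characters labelled by $\lambda$ have core $\gamma$ exactly when $\xi$
does. In that case the $2$-quotient of $\xi$ is $(\alpha,\alpha^*)$, with
$\alpha$ arbitrary, and we have $|\xi|=|\gamma|+4|\alpha|$ and
$r=|\alpha|+\nu(h_\alpha)$. Summing over $\alpha$ and $\beta$ gives
$x^{|\gamma|}\Phi_1(tx^4)\Phi_3(tyx^2)$.
\end{proof}

\section{An exponential formula for chains}\label{part4}

Let $\mathbf s\in\BB$ be the element whose component of degree $n$ is
$\sum_\sigma(-1)^{|\sigma|}[(\sym_n)_\sigma]$, the sum being over the
$\sym_n$-orbits of chains of $\sym_n$ starting at $1$. Define $\mathbf a$
in the same way, using only the chains of $\A_n$.

Let $V=\F_p^c$. For a composition $\alpha$ of $c$, let $P_\alpha$ be the
corresponding parabolic subgroup of $\GL_c=\GL_c(p)$. We put
$$\mu_c=\mu_V=\sum_\alpha(-1)^{\ell(\alpha)}\,\GL_c/P_\alpha,\qquad
\mathbf m_c=\sum_\alpha(-1)^{\ell(\alpha)}[V\rtimes P_\alpha].$$
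Thus $\mu_c$ is a virtual $\GL_c$-set. The groups $V\rtimes P_\alpha$ act
on $V$ by affine maps, so that $\mathbf m_c\in\BB$ has degree $p^c$. In
particular, $\mathbf m_0=[\sym_1]$ and $\mathbf m_1=-[N]$.

Virtual sets are determined by their numbers of fixed points. If a group
$L$ acts linearly on $V$, its number of fixed points on $\mu_V$ is
$\mu_L(V)=\mu_L(0,V)$, where $\mu_L$ is the M\"obius function of the
lattice of $L$-submodules. For a submodule $R$, Crapo's complementation
theorem (cf \cite[Chapter 3]{St}) gives
\begin{equation}\label{crapo}
\mu_L(V)=\sum_{R'}\mu_L(R)\,\mu_L(R'),
\end{equation}
where $R'$ runs over the $L$-invariant complements of $R$.

For $u\in\BB$ and an $L$-set $\Omega$ of size $n$, let $u(\Omega)$ be the
number of fixed points of $L$ on the component of degree $n$ of $u$. Then
$(uv)(\Omega)=\sum u(\Omega')v(\Omega\setminus\Omega')$, where $\Omega'$
runs over the $L$-stable subsets. Moreover
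\begin{equation}\label{marks}
(\Exp u)(\Omega)=\sum_\Pi\ \prod_{\Delta\in\Pi/L}u(\Delta),
\end{equation}
where $\Pi$ runs over the $L$-invariant set partitions of $\Omega$, and a
part $\Delta$ is viewed as a set for its stabilizer $L_\Delta$. Indeed, for
$u=[H]$, a point of $\sym_{em}/(H\wr\sym_m)$ is a partition into parts of
size $e$, together with a point of the corresponding copy of $\sym_e/H$ for
each part. The general case follows because both sides turn sums into
products.

Finally, we have
\begin{equation}\label{elementary}
\mathbf s(\Omega)=\sum_E\mu_L(E),
\end{equation}
where $E$ runs over the $L$-invariant elementary abelian $p$-subgroups of
$\Sym(\Omega)$, including $1$. To see this, note that the invariant chains
with last term $Q$ contribute the M\"obius number of the lattice of
$L$-invariant normal subgroups of $Q$. This number vanishes if the Frattini
subgroup of $Q$ is non-trivial, as that subgroup then has no complement.
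The same formula holds for $\mathbf a$, with $E$ restricted to groups of
even permutations.

Exponential formulas for such invariants of symmetric groups go back to
Bouc \cite{Bo}, and a reduction to linear groups also underlies \cite{OU1}.
We give a direct proof of the version we need.

\begin{proposition}\label{exponential}
We have $\mathbf s=\Exp\bigl(\sum_{c\geq0}\mathbf m_c\bigr)$.
\end{proposition}

\begin{proof}
Put $\mathbf m=\sum\mathbf m_c$. The regular elementary abelian subgroups
of $\sym_{p^c}$ are conjugate, with normalizer $V\rtimes\GL_c$. Hence
$\mathbf m(\Omega)$ is the part of the sum (\ref{elementary}) in which $E$
is regular, or equivalently transitive.

Fix a finite group $L$ and an $L$-set $\Omega$. Let $W_r$ be the free
$\F_pL$-module of rank $r$. We count the $L$-equivariant homomorphisms
$W_r\to\Sym(\Omega)$ in two ways. By M\"obius inversion, the number with
image $E$ is $\sum_{E'\leq E}\mu_L(E',E)|E'|^r$. This is a polynomial in
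$p^r$ with constant term $\mu_L(E)$. So the total number is a polynomial in
$p^r$ with constant term $\mathbf s(\Omega)$.

On the other hand, the orbits of $W_r$ form an $L$-invariant partition
$\Pi$. A homomorphism with given $\Pi$ amounts to an
$L_\Delta$-equivariant homomorphism $W_r\to\Sym(\Delta)$ with transitive
image for each $\Delta\in\Pi/L$. Now $W_r$ is free of rank $r|L:L_\Delta|$
over $\F_pL_\Delta$. By the same argument, the number of choices for
$\Delta$ is a polynomial in $p^r$ with constant term $\mathbf m(\Delta)$.
The two counts agree for all $r$, so their constant terms agree, and we
conclude by (\ref{marks}).
\end{proof}

\begin{lemma}\label{even}
We have $\mathbf a=\mathbf u\,\mathbf s$, where $\mathbf u=1$ if $p$ is
odd and $\mathbf u=1+[\sym_2]$ if $p=2$.
\end{lemma}

\begin{proof}
Only $p=2$ needs an argument. Suppose that a group $E$ in
(\ref{elementary}) contains odd permutations, and let $E_0$ be its even
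part. By (\ref{crapo}), $\mu_L(E)$ is $-\mu_L(E_0)$ times the number of odd
elements of $E$ fixed by $L$. Hence
$$\mathbf a(\Omega)-\mathbf s(\Omega)=\sum_g\ \sum_{E_0\leq C_g}
\mu_L(E_0).$$
Here $g$ runs over the odd involutions fixed by $L$, the group $C_g$
consists of the even permutations commuting with $g$, and $E_0$ is
$L$-invariant and elementary abelian. The inner sum is minus the reduced
Euler characteristic of the poset of non-trivial $L$-invariant
$2$-subgroups of $C_g$. If $g$ is a product of at least three disjoint
transpositions, then $O_2(C_g)\neq1$ and this poset is contractible. If $g$
is a transposition with support $\Delta$, then $C_g$ is $L$-equivariantly
isomorphic to $\Sym(\Omega\setminus\Delta)$, and the inner sum is
$\mathbf s(\Omega\setminus\Delta)$. Thus
$\mathbf a-\mathbf s=[\sym_2]\,\mathbf s$.
\end{proof}

Let $\mathbf f$ be the part of the sum defining $\mathbf a$ in which the
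last term of the chain has no fixed point. Its constant term is $1$.
Separating the fixed points of a chain gives
$\mathbf a=\mathbf e\,\mathbf f$. Since $\mathbf e=\Exp(\mathbf m_0)$ is
invertible, we obtain
\begin{equation}\label{free}
\mathbf f=\mathbf u\cdot\Bigl(\sum_{w\geq0}[G_{p,w}]\Bigr)^{-1}\cdot
\prod_{c\geq2}\Exp(\mathbf m_c).
\end{equation}

\section{Cancellation in affine groups}\label{part5}

\subsection{General linear groups}
Let $\eta$ be a linear character of a finite group $Y$. For $H\leq Y$, put
$$\kappa(Y;Y/H,\eta)=\sum_{\chi\in\Irr(H),\ \eta\chi=\chi}t^{d(\chi)},$$
and extend this linearly to virtual $Y$-sets. The value of $\kappa$ is
unchanged by induction of sets, and it is multiplicative on direct
products. We shall use two further rules. If $U$ is abelian, and $v$ and
$\eta$ are inflated from $Y$, then Clifford theory gives
\begin{equation}\label{little}
\kappa(U\rtimes Y;v,\eta)=t^{\nu(|U|)}\sum_{\varphi\in\Irr(U)/Y}
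\kappa(Y_\varphi;v,\eta).
\end{equation}
If $Y$ acts linearly on $V$, stabilizes a subspace $R$, and is transitive
on the complements $R'$ of $R$, then (\ref{crapo}) gives an equality of
virtual $Y$-sets
\begin{equation}\label{complement}
\mu_V=\Ind_{Y_{R'}}^Y(\mu_R\times\mu_{R'}).
\end{equation}

The first case of the next lemma is the theorem of Olsson and Uno
\cite{OU2}, summed over the blocks. The second is closely related to
Sukizaki's work on special linear groups \cite{Su}. We prove both together.

\begin{lemma}\label{linear}
Let $\omega$ be a character of $\F_p^\times$ of order $h\in\{1,2\}$, and
let $n\geq1$. Then $\kappa(\GL_n;\mu_n,\omega\circ\det)$ equals $-(p-1)$ if
$h=1$, and $0$ if $h=2$.
\end{lemma}

\begin{proof}
Let $P_{k,l}=U\rtimes(\GL_k\times\GL_l)$ be the stabilizer of $\F_p^k$ in
$\GL_{k+l}$. For $j\in\Z/h\Z$, put
$M_j(l)=\kappa(\GL_l;\mu_l,\omega^j\circ\det)$, so that $M_j(0)=1$, and
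$$F_j(k,l)=t^{-\binom{k+l}2}\,\kappa\bigl(P_{k,l};\mu_l,
(\omega\circ\det)\times(\omega^j\circ\det)\bigr).$$
We set $F_j(k,l)=0$ for $k<0$. Sorting the compositions of $n$ by their
first part gives
\begin{equation}\label{sumzero}
\sum_{l=0}^nF_1(n-l,l)=0\qquad(n\geq1).
\end{equation}

Identify $\Irr(U)$ with $\Hom(\F_p^k,\F_p^l)$, whose orbits are classified
by the rank. Let $\varphi$ have rank $r$ and image $R$. Its stabilizer in
$\GL_k\times\GL_l$ is transitive on the complements of $R$, and the
subgroup fixing one of them is $P_{k-r,r}\times\GL_{l-r}$. The factor
$\GL_r$ of $P_{k-r,r}$ acts on both $\F_p^k/\ker\varphi$ and $R$. So
(\ref{little}) and (\ref{complement}) give
\begin{equation}\label{recursion}
F_j(k,l)=t^{-\binom l2}\sum_{r=0}^lF_{j+1}(k-r,r)\,M_j(l-r).
\end{equation}

By Green's classification \cite{Gr}, the characters $\chi$ of $\GL_n$
correspond to the sequences $(g_1,g_2,\dots)$ of monic polynomials over
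$\F_p$ with non-zero constant terms and $\sum i\deg g_i=n$. Here
$\nu(\chi(1))=\sum\binom i2\deg g_i$, and multiplication by the quadratic
character of the determinant changes the sign of all the roots. Hence
\begin{equation}\label{green}
F_1(n,0)=\sum_{\lambda\vdash n}q(\lambda),\qquad
q(\lambda)=\prod_i t^{-m_i\binom i2}\,b(m_i).
\end{equation}
In this formula $m_i$ is the multiplicity of $i$ in $\lambda$. We have
$b(0)=1$ and $b(m)=(p-1)p^{m/h-1}$ if $m$ is a positive multiple of $h$,
while $b(m)=0$ otherwise. Let $q_l(n)$ be the sum of the $q(\lambda)$ over
the partitions of $n$ with smallest part $l$, and $q_{>l}(n)$ the sum over
those with all parts greater than $l$. Thus $q_{>l}(0)=1$.

We prove by induction on $n$ that $F_1(n-l,l)=-q_l(n)$ for $1\leq l\leq n$,
first for $h=1$ and then for $h=2$. The case $l=n$ says that
$M_1(n)=-b(1)$, which is the lemma. Let $l<n$ and $k=n-hl$. The values
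$M_j(1),\dots,M_j(l)$ are already known. Applying (\ref{recursion}) $h$
times, and then (\ref{green}) and the induction hypothesis, we get
\begin{align*}
F_1(n-l,l)&=t^{-h\binom l2}\Bigl(F_1(k-l,l)-(p-1)\sum_{r<l}F_1(k-r,r)
\Bigr)\\
&=-t^{-h\binom l2}\bigl(p\,q_l(k)+(p-1)\,q_{>l}(k)\bigr)=-q_l(n).
\end{align*}
The last equality comes from adding $h$ parts equal to $l$ to a partition
of $k$, and all terms vanish if $k<0$. The remaining case $l=n$ now follows
from (\ref{sumzero}) and (\ref{green}).
\end{proof}

\subsection{Affine groups}

\begin{proposition}\label{affine}
Let $c\geq2$. Then $K_i(\mathbf m_c)=0$ for $i=1,2,3$, except that
$K_3(\mathbf m_2)=-tx^4$ when $p=2$.
\end{proposition}

\begin{proof}
The group $\GL_c$ has two orbits on $\Irr(V)$. The stabilizer of
$\varphi\neq1$ is transitive on the lines complementary to $\ker\varphi$,
with point stabilizer $\GL_{c-1}$. Since $\mu_1$ is minus a point,
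(\ref{little}) and (\ref{complement}) give
\begin{equation}\label{difference}
\kappa(V\rtimes\GL_c;\mu_c,\eta)=t^c\bigl(\kappa(\GL_c;\mu_c,\eta)-
\kappa(\GL_{c-1};\mu_{c-1},\eta)\bigr).
\end{equation}
With $\eta=1$, Lemma~\ref{linear} shows that $K_1(\mathbf m_c)=0$.

\smallskip\noindent\emph{The case $p$ odd.}
A matrix $\operatorname{diag}(g,1,\dots,1)$, with $g$ a generator of
$\F_p^\times$, acts on $V$ as a product of $p^{c-1}$ cycles of length
$p-1$. So $\eps$ is the quadratic character of the determinant, and
$K_2(\mathbf m_c)=0$ by (\ref{difference}) and Lemma~\ref{linear}.

The preimage of $V$ in $\tS_{p^c}$ is $V\times\langle z\rangle$. The group
$\SL_c(p)$ has trivial Schur multiplier and an abelianization of odd order
(cf \cite{At}), so its preimage also splits, in a unique way. As
$\GL_c/\SL_c$ is cyclic, the preimage of $V\rtimes\GL_c$ has a linear spin
character. Multiplication by this character shows that
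$K_3(H)=K_2(H)+\frac12(K_1(H)-K_2(H))y$ for all $H\leq V\rtimes\GL_c$.
Hence $K_3(\mathbf m_c)=0$.

\smallskip\noindent\emph{The case $p=c=2$.}
Here $\mathbf m_2=[D_8]-[\sym_4]$. Each of these two groups has exactly one
$\eps$-stable character, of degree $2$, so $K_2(\mathbf m_2)=0$. The spin
characters of $\tS_4$ are a pair of degree $2$ and a stable character of
degree $4$. Those of $\widetilde D_8$ are a pair of degree $2$. Thus
$K_3(\sym_4)=t^2y+t$ and $K_3(D_8)=t^2y$, as required.

\smallskip\noindent\emph{The case $p=2$, $c\geq3$.}
The affine group is perfect, so $\eps$ is trivial on it, and
$K_2(\mathbf m_c)=K_1(\mathbf m_c)=0$. A non-trivial translation is a
product of $2^{c-1}$ transpositions. This number is divisible by $4$, so
its lifts are involutions, and $\widetilde V$ is elementary abelian. The
set $\Sigma$ of spin characters of $\widetilde V$ is an affine space over
the dual space $V^*$, and $\GL_c$ acts on it.

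Suppose that there is no fixed point on $\Sigma$. As $H^1(\GL_c(2),V^*)=0$
for $c\geq4$ (cf \cite{Be}), we have $c=3$. The group $\GL_3(2)$ has no
proper subgroup of index less than $7$, so it is transitive on $\Sigma$,
with a stabilizer $F$ of order $21$. All subgroups of $F$ have trivial
Schur multiplier, and Clifford theory gives
$K_3(\mathbf m_3)=t^3\kappa(F;\mu_3,1)x^8$. Now $F$ is transitive on the
$7$ points, the $7$ lines and the $21$ flags of the projective plane.
Therefore $\kappa(F;\mu_3,1)=-5+3+3-1=0$.

Suppose that there is a fixed point. Its kernel is an invariant complement
to $\langle z\rangle$ in $\widetilde V$, so the preimage of the affine
group is $V\rtimes\widetilde{\GL}_c$. Then (\ref{difference}) holds with
$\kappa$ replaced by the function $\kappa^-$ which sums $t^{\delta(\chi)}$
over the spin characters. It is thus enough to prove that
\begin{equation}\label{twisted}
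\kappa^-(\GL_r(2);\mu_r)=-1
\end{equation}
for $r\in\{c-1,c\}$ and every central extension of $\GL_r(2)$ by
$\langle z\rangle$. If the extension has a linear spin character, this
follows from Lemma~\ref{linear}. By the list of Schur multipliers
\cite{At}, the only other extensions are $\SL_2(7)$ for $r=3$ and $\tA_8$
for $r=4$.

The spin degrees of $\SL_2(7)$ are $4,4,6,6,8$. They are $2,2,4$ for each
of the two maximal parabolic subgroups, and $2,2$ for the Borel subgroup.
The left side of (\ref{twisted}) is therefore
$$-(2t^2+2t+1)+2(2t^2+t)-2t^2=-1.$$
The proposition is now proved for $c\leq3$, and we use this to deal with
$\tA_8$. Since $\mathbf m_c$ has degree at least $16$ for $c\geq4$,
formula (\ref{free}), Lemma~\ref{wreath} and Proposition~\ref{quotient}
give
$$K_3(\mathbf a)\equiv\Phi_3\,K_3(\mathbf u)\,\Theta_3^{-1}
=(1+tyx^2)\sum_{k\geq0}x^{k(k+1)/2}\pmod{x^{16}}.$$
The coefficient of $x^8$ is $ty$. By Lemma~\ref{clifford}, the
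corresponding alternating sum over the spin characters of the chain
stabilizers in $\tA_8$ is obtained by the linear substitution
$t^d\mapsto2t^d$, $t^dy\mapsto t^{d-1}$. It is thus equal to $1$. The
complex of chains of $\A_8\cong\GL_4(2)$ is equivariantly homotopy
equivalent to the building (cf \cite{TW}). Hence the alternating sum of
its orbits of chains is the virtual set $-\mu_4$. This proves
(\ref{twisted}) in the last case.
\end{proof}

\section{The conjecture for $\A_n$}\label{part6}

\subsection{Proof of Theorem~\ref{count}}
By Proposition~\ref{affine} and Lemma~\ref{wreath}, we have
$K_i(\Exp\mathbf m_c)=1$ for $c\geq2$, except that
$K_3(\Exp\mathbf m_2)=\Phi_1(tx^4)^{-1}$ when $p=2$. In all cases,
(\ref{free}) becomes
$$K_i(\mathbf f)=K_i(\mathbf u)\,\Theta_i^{-1}.$$

Let $\gamma$ be the core of $b$. As $w>0$, no other block of $\tS_n$ has
this core. In the sum $\sum_\sigma(-1)^{|\sigma|}K_i((\sym_n)_\sigma)$,
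keep only the characters whose block induces to $b$. Sort the chains by the
number of fixed points of their last term. By Lemma~\ref{blocks}, the
result is the coefficient of $x^n$ in $\Phi_{i,\gamma}K_i(\mathbf f)$. By
Proposition~\ref{quotient}, this series is either zero or
$$\Phi_{i,\gamma}\,K_i(\mathbf f)=y_\gamma\,x^{|\gamma|}\,K_i(\mathbf u).$$
The right side is a polynomial in $x$, of degree $|\gamma|$ if $p$ is odd
and of degree at most $|\gamma|+2$ if $p=2$. Since $n=|\gamma|+pw$, the
coefficient of $x^n$ vanishes.

For $\zeta=1$, the cases $i=1$ and $i=2$ are assertions (1) and (2). For
$\zeta=-1$, take $i=3$. The coefficient of $t^{d-\nu(2)}$ gives (2), and
adding twice the coefficient of $t^{d-\nu(2)}y$ gives (1). \qed

\subsection{Proof of Theorem~\ref{main}}
For the given values of $n$, the covering groups $G$ are $\A_n$ and
$\tA_n$, and all their automorphisms are induced by $X$.

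Suppose that $Z=O_p(G)$, and let $b$ be a block of $X$ covering $B$. The
image in $\sym_n$ of a defect group of $b$ is trivial if $b$ has weight
$0$. It is generated by a transposition if $p=2$ and $b$ has weight $1$. In
both cases $B$ would have defect group $Z$, which is excluded. Hence
Theorem~\ref{count} applies to $b$. When $X=\sym_n$, we use it with
$\zeta=1$ for the block of $\tS_n$ with the same core.
Proposition~\ref{reduction} now gives the conjecture.

The only other case is $G=\tA_n$, $p=2$ and $Z=1$. Given a chain, let $D_j$
be its last term not containing $z$. Delete $D_j\langle z\rangle$ from the
chain if it occurs, and insert it otherwise. This standard involution is
$\Gamma$-equivariant, changes the parity of the length, and preserves
stabilizers. Leaving $\theta$ unchanged, we obtain the required bijection.
\qed

\subsection{Consequences}
By \cite[Proposition 6.8]{Sp17}, Theorem~\ref{main} has the following
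reformulation.

\begin{corollary}
For $n=5$ and $n\geq8$, the simple group $\A_n$ satisfies the inductive
condition for Dade's conjecture \cite[Definition 6.7]{Sp17} at every prime.
\end{corollary}

Our last result contains the theorems of \cite{OU1} and \cite{An}, and
extends them to spin characters.

\begin{corollary}
For $n\geq5$, Dade's projective conjecture holds for both double covers of
$\sym_n$, at every prime.
\end{corollary}

\begin{proof}
Repeat the proof of Theorem~\ref{count} with the chains of $\sym_n$ in
place of those of $\A_n$. This replaces $\mathbf a$ by $\mathbf s$, and
hence $\mathbf u$ by $1$. The generating series of the alternating sums for
the core $\gamma$ becomes $y_\gamma x^{|\gamma|}$. So these sums vanish for
every block of positive weight, every defect and each character of
$\langle z\rangle$. The case $p=2$, $Z=1$ follows from the involution
above.
\end{proof}

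\end{document}
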